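# Trembles and Correlation in Fluid Queuing Networks: Thin Flows with Resetting in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the complexity of computing *thin flows with resetting*, the static objects from which Nash flows over time are assembled. They always exist, but polynomial-time algorithms were known only without resetting arcs or in series-parallel networks. We show that an exact thin flow can be computed in polynomial time in every network.

First, we let particles tremble, so that each node absorbs a vanishing amount $\epsilon$ of flow. Then, we allow a correlation device to randomize over node labels, and we require flow conservation only in a weighted expectation. This gives a *trembling* LP with one constraint per node and infinitely many variables. We prove that the relaxation loses nothing, since every optimal device selects the labels of the perturbed thin flow. We solve the LP by an ellipsoid against hope procedure, and we recover an exact solution for $\epsilon=0$ from a single value of $\epsilon$ of polynomial size.

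The separation oracle turns out to be Walras's law for a linear exchange market whose agents are the arcs. Combined with a theorem of Garg and Végh, this makes the problem solvable in *strongly* polynomial time. As a consequence, the first $K$ phases of a Nash flow over time can be computed in time polynomial in $K$ and in the size of the network.

## 1 Introduction

The *fluid queuing model* (Vickrey 1969) is the standard model of selfish routing over time. Infinitesimal particles travel from a source to a sink, and a queue forms on an arc whenever its inflow exceeds its capacity. In a *Nash flow over time*, every particle takes a quickest path given the queues that it meets.

Koch and Skutella (2011) discovered that the derivatives of such an equilibrium solve a static system, called a *thin flow with resetting*. Cominetti, Correa, and Larré (2015) introduced the normalized form used here and proved that a solution always exists, with unique node labels. An equilibrium is then built in phases, by computing a thin flow and following it until the queue pattern changes. Thin flows also underlie the known results on long-term behavior (Cominetti, Correa, and Olver 2022) and on uniqueness and continuity (Olver, Sering, and Vargas Koch 2021).

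The weak point of this construction is that even a single phase was not known to be efficiently computable. Koch and Skutella (2011) give a polynomial-time algorithm when no arc is resetting, *i.e.*, when no queue is present. The general problem lies in $\mathsf{PPAD}$ (Cominetti, Correa, and Larré 2015; Kaiser 2022). Kaiser (2022) writes it as a linear complementarity problem and solves it in polynomial time in series-parallel networks. To the best of our knowledge, the case of arbitrary networks has remained open.

Our approach comes from equilibrium refinement. Marchesi and Gatti (2021) study correlated equilibria of sequential games under the trembles of Selten (1975). They encode the problem as a *trembling* LP in the sense of Farina, Gatti, and Sandholm (2018), with few constraints and exponentially many variables. They fix a negligible perturbation and solve the LP by the *ellipsoid against hope* (EAH) method (Papadimitriou and Roughgarden 2008; Huang and von Stengel 2008). We carry this scheme over to a problem in which no correlation is allowed in the solution.

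**Original Contributions.** We prove that a thin flow with resetting can be computed exactly in polynomial time in any network (Theorem 5). The result also covers the speed ratios that arise in time-varying networks (Pham and Sering 2020).

We first introduce *perturbed networks*, whose thin flows have positive labels and have only thin flows of the original network as limit points (Theorem 1). We then relax the problem to *correlated labelings*, and we show that these collapse onto the perturbed thin flow, with an explicit error bound (Theorems 2 and 3). Next, we compute a correlated labeling by EAH (Theorem 4) and extract an exact limit solution from it (Lemma 3). Finally, we identify thin flows with equilibria of a linear exchange market. This gives a second proof of Theorem 5, which relies on the algorithm of Garg and Végh (2019) and yields a strongly polynomial bound (Theorem 6).¹

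¹ Appendix B contains all the proofs. Appendix A states the two algorithmic results that we use as black boxes, besides linear programming.

## 2 Preliminaries

### 2.1 Thin Flows with Resetting

A *network* is an acyclic directed graph $(V,E)$, possibly with parallel arcs, with a source $s$ and a sink $t\neq s$. Every node is reachable from $s$. We let $n:=|V|$ and $m:=|E|$, and we write $e=vw$ for an arc with tail $v$ and head $w$.

Each arc has a rational *capacity* $\nu_e>0$ and a rational *speed ratio* $\gamma_e\ge 0$. Arcs with $\gamma_e=0$ are called *resetting*. In the classical problem, all the other arcs have $\gamma_e=1$. We define

$$\rho_e(\ell_v,x_e):=\max\{\gamma_e\ell_v,\;x_e/\nu_e\}.$$

The input also specifies a rational *inflow rate* $u>0$. The *demands* are $d_t:=u$ and $d_v:=0$ for $v\notin\{s,t\}$. A *$d$-flow* is a vector $x\in\mathbb R^E_{\ge0}$ whose inflow minus outflow equals $d_v$ at every $v\ne s$.

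**Definition 1.** A (normalized) *thin flow with resetting* is a pair $(\ell,x)$, where $x$ is a $d$-flow and $\ell\in\mathbb R^V$ is a vector of *labels* with $\ell_s=1$, such that

$$\ell_w=\min_{e=vw\in E}\rho_e(\ell_v,x_e)\qquad\forall w\neq s,\tag{1}$$

$$\ell_w=\rho_e(\ell_v,x_e)\qquad\forall e=vw\in E:\ x_e>0.\tag{2}$$

From now on we simply say *thin flow*.

**Additional Notation.** We let $D$ be a common denominator of all the numbers $\nu_e$, $\gamma_e$, and $u$. We let $H$ be the largest of the integers $D$, $D\nu_e$, $D\gamma_e$, and $Du$. Thus $\log H$ is polynomial in the input size, $1/H\le\nu_e\le H$, and $\gamma_e,u\le H$. We set $\Lambda:=nH^n$.

### 2.2 Nash Flows over Time

Consider a directed graph with capacities $\nu_e$, rational transit times $\Delta_e\ge0$, and constant inflow rate $u$. Assume that all nodes are reachable from $s$ and that no cycle has zero transit time. Let $L_v(\theta)$ be the earliest time at which a particle leaving $s$ at time $\theta$ can reach $v$.

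We use the following construction (Koch and Skutella 2011; Cominetti, Correa, and Larré 2015). Initially, $L(0)$ is the vector of shortest-path distances from $s$. At time $\theta$, let

$$z_e:=L_w(\theta)-L_v(\theta)-\Delta_e\qquad\text{for } e=vw.$$

The arcs with $z_e\ge0$ form a network, in which we set $\gamma_e=0$ if $z_e>0$ and $\gamma_e=1$ if $z_e=0$. If $(\ell,x)$ is a thin flow of this network, then routing particles according to $x$ extends the equilibrium, with $L(\theta+\alpha)=L(\theta)+\alpha\ell$. The extension is valid until some nonzero $z_e$ reaches zero. This interval, which may be unbounded, is a *phase*.

### 2.3 Ellipsoid Against Hope and Market Equilibria

EAH handles an LP with few constraints and too many variables by running the ellipsoid method on a dual system known to be infeasible. The cuts found along the way identify polynomially many primal variables that suffice. Anagnostides et al. (2025) use the method for variational inequalities under the Minty condition. Daskalakis, Farina, and Zhang (2026) use it for $\ell_p$-contractions with even $p$, by showing that a relaxed, randomized solution must sit on the true fixed point. Our Theorem 3 has the same form.

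The inequality behind Theorem 3 is a quantitative network version of the lemma of Arrow, Block, and Hurwicz (1959) on gross substitutes. Codenotti, Pemmaraju, and Varadarajan (2005) use that lemma as a separation oracle for exchange economies. Our proof also uses the fact that logarithms of prices cancel along a circulation, as in the convex program of Devanur, Garg, and Végh (2016). Linear exchange markets were solved in polynomial time by Jain (2007), and in strongly polynomial time by Garg and Végh (2019). We are not aware of an earlier link between these markets and thin flows.

## 3 Trembles in Thin Flows

A node that carries no flow may have label zero, and its label leaves no trace in the flow. This is the analogue of an information set off the equilibrium path. We remove such nodes by letting a few particles mistake each node for their destination.

**Definition 2.** For $\epsilon\in[0,1]$, the *perturbed network* $\mathcal N_\epsilon$ is the given network with demands $d^\epsilon_v:=d_v+\epsilon$ for all $v\ne s$. Its thin flows are defined as in Definition 1, with $d^\epsilon$ in place of $d$.

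It is convenient to send the absorbed flow back to the source. For every $v\neq s$ with $d_v^\epsilon>0$, we add a resetting *return arc* $vs$ of capacity $d^\epsilon_v$. We let $E_\epsilon$ consist of $E$ and the return arcs. We can now separate the behavior of single arcs from flow conservation.

**Definition 3.** A *response* of $\mathcal N_\epsilon$ is a pair $(\ell,x)\in\mathbb R^V_{\ge0}\times\mathbb R^{E_\epsilon}$ with $\ell_s=1$ such that, for every $e=vw\in E_\epsilon$,

$$0\le x_e\le\nu_e\ell_w,\qquad x_e>0\Rightarrow\ell_w\ge\gamma_e\ell_v,\qquad x_e<\nu_e\ell_w\Rightarrow\ell_w\le\gamma_e\ell_v.\tag{3}$$

A response is *positive* if all its labels are positive. It is *balanced* if $x$ is a circulation on $E_\epsilon$.

Conditions (3) force $x_e=d^\epsilon_v$ on each return arc $e=vs$. Hence, a response is balanced if and only if the restriction of $x$ to $E$ is a $d^\epsilon$-flow.

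**Lemma 1.** Every thin flow of $\mathcal N_\epsilon$, extended to the return arcs, is a balanced response. Conversely, let $(\ell,x)$ be a balanced response, and compute $\ell'$ from $x$ by applying (1) in topological order with $\ell'_s=1$. Then $\ell'$ and the restriction of $x$ to $E$ form a thin flow of $\mathcal N_\epsilon$.

**Example of Perturbed Thin Flow.** Let $V=\{s,a,b,t\}$ and $u=6$. The arc $at$ is resetting and has capacity $2$. The arcs $sa$, $st$, $ab$, and $bt$ have $\nu_e=\gamma_e=1$.

The thin flow has $x_{sa}=x_{at}=4$ and $x_{st}=2$, with $\ell_a=\ell_b=4$ and $\ell_t=2$. Since $b$ carries no flow, every $\ell_b\in[2,4]$ gives a balanced response of $\mathcal N_0$. In $\mathcal N_\epsilon$, instead, we have $\ell_t=2+\epsilon/3$ and $\ell_a=\ell_b=4+8\epsilon/3$. Thus, the trembles select the correct label of $b$ in the limit.

**Properties of Perturbed Thin Flows.** The behavior seen in the example is general.

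**Theorem 1.** The following statements hold.

- For every $\epsilon\in[0,1]$, the network $\mathcal N_\epsilon$ has a thin flow.
- The labels of any such thin flow are at most $\Lambda$, and they are positive if $\epsilon>0$.
- Every limit point of thin flows of $\mathcal N_\epsilon$, as $\epsilon\to0$, is a thin flow of $\mathcal N_0$.

## 4 Correlated Labelings of Perturbed Networks

Responses are easy to construct, and the difficulty lies in making one balanced. We therefore let a correlation device draw a response, and we ask for balance only on average. For a positive response $\pi=(\ell,x)$, we define the *scaled imbalance* at $v\in V$ as

$$c_v(\pi):=\frac1{\ell_v}\Big(\sum_{e=vw\in E_\epsilon}x_e-\sum_{e=wv\in E_\epsilon}x_e\Big).$$

**Definition 4.** For $\delta\ge0$, a *$\delta$-correlated labeling* of $\mathcal N_\epsilon$ is a finitely supported distribution $\mu$ over positive responses such that $\mathbb E_{\pi\sim\mu}[c_v(\pi)]\le\delta$ for every $v\in V$.

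One might expect the imbalances of poor responses to cancel out. The next theorem rules this out, since one fixed linear functional is positive on every response with the wrong labels.

**Theorem 2.** Let $\epsilon\in(0,1]$, and let $(\ell^*,x^*)$ be a thin flow of $\mathcal N_\epsilon$. Every positive response $\pi=(\ell,x)$ satisfies

$$\langle\ell^*,c(\pi)\rangle\;\ge\;\epsilon\sum_{v\ne s}\Big(\sqrt{\ell^*_v/\ell_v}-1\Big)^2.$$

The trembles play two roles here. They make $\ell^*$ positive, and they tie every node directly to the source, which produces the right-hand side.

By taking expectations, we see that a $0$-correlated labeling only draws responses with labels $\ell^*$. We need a robust form of this fact.

**Theorem 3.** Let $\epsilon$ and $\ell^*$ be as in Theorem 2, let $\eta\in(0,\frac14]$, and let $0\le\delta\le\epsilon\eta^2/(n\Lambda)$. The support of every $\delta$-correlated labeling of $\mathcal N_\epsilon$ contains a response $(\ell,x)$ with $\|\ell-\ell^*\|_\infty\le4\eta\Lambda$.

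## 5 Computing a Thin Flow in General Networks

The algorithm has three parts: *(i)* a trembling LP that describes correlated labelings; *(ii)* a rule that turns an approximate solution for one small $\epsilon$ into an exact solution for $\epsilon=0$; and *(iii)* an EAH procedure that produces the approximate solution.

**Trembling LP for Thin Flows.** Let $\Pi_\epsilon$ be the set of positive responses of $\mathcal N_\epsilon$. We introduce a variable $\mu[\pi]$ for every $\pi\in\Pi_\epsilon$, with only finitely many of them allowed to be nonzero:

$$\min_{\mu\ge0,\ \delta}\ \delta\quad\text{s.t.}\quad\sum_{\pi\in\Pi_\epsilon}\mu[\pi]=1,\qquad\sum_{\pi\in\Pi_\epsilon}\mu[\pi]\,c_v(\pi)\le\delta\quad\forall v\in V.\tag{4}$$

For $\epsilon>0$, the optimal value is zero. A thin flow attains this value, and Theorem 2 excludes negative ones.

**Limit Solutions of the Trembling LP.** We do not need to follow the solutions as $\epsilon\to0$. Let

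$$k:=n+m,\qquad \tau:=\frac1{2\,(k+1)!\,H^{k+1}}.$$

Given estimated labels $\tilde\ell$, let $g_e:=\tilde\ell_w-\gamma_e\tilde\ell_v$ for each $e=vw\in E$. We define a linear system $S(\tilde\ell)$ in the variables $(\ell,x)\in\mathbb R^V\times\mathbb R^E$. It requires that $\ell\ge0$, that $\ell_s=1$, and that $x$ is a $d$-flow. For every $e=vw\in E$, it also requires $x_e\le\nu_e\ell_w$ and

$$\begin{cases}x_e=\nu_e\ell_w\ \text{ and }\ \ell_w\ge\gamma_e\ell_v&\text{if }g_e>\tau/2,\\ x_e=0\ \text{ and }\ \ell_w\le\gamma_e\ell_v&\text{if }g_e<-\tau/2,\\ \ell_w=\gamma_e\ell_v&\text{otherwise.}\end{cases}\tag{5}$$

**Lemma 3.** For every $\tilde\ell$, each solution to $S(\tilde\ell)$, extended to the return arc, is a balanced response of $\mathcal N_0$. Moreover, $S(\tilde\ell)$ is feasible whenever $\|\tilde\ell-\ell^*\|_\infty\le\tau/(4H)$, where $\ell^*$ is the label vector of a thin flow of $\mathcal N_\tau$.

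**EAH Procedure.** Since Problem (4) has value zero, the following dual system is infeasible:

$$y\ge0,\qquad\langle y,c(\pi)\rangle>0\quad\forall\pi\in\Pi_\epsilon.\tag{6}$$

To find a violated constraint, we use the dual point itself as a vector of labels.

**Lemma 4.** Given $y\in\mathbb R^V_{>0}$, let $\ell:=y/y_s$. For $e=vw\in E_\epsilon$, let $x_e:=\nu_e\ell_w$ if $\ell_w>\gamma_e\ell_v$, and let $x_e:=0$ otherwise. Then $\pi(y):=(\ell,x)$ is a positive response, and $\langle y,c(\pi(y))\rangle=0$.

We run the ellipsoid method on System (6) with this oracle. Then, we solve Problem (4) restricted to the responses that the oracle has returned.

**Theorem 4.** Given rationals $0<\delta\le\epsilon\le1$, a $\delta$-correlated labeling of $\mathcal N_\epsilon$ can be computed in time polynomial in the encoding lengths of the network, $\epsilon$, and $\delta$.

The complete algorithm is as follows.

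1. Set $\epsilon:=\tau$, $\eta:=\tau/(16H\Lambda)$, and $\delta:=\epsilon\eta^2/(n\Lambda)$.
2. Compute a $\delta$-correlated labeling $\mu$ of $\mathcal N_\epsilon$.
3. For each response $(\tilde\ell,\tilde x)$ in the support of $\mu$, try to solve $S(\tilde\ell)$. Stop at the first feasible system.
4. Turn its solution into a thin flow by Lemma 1.

**Theorem 5.** An exact, rational thin flow with resetting can be computed in deterministic polynomial time in every network.

**Corollary 1.** In the setting of Section 2.2, the first $K$ phases of a Nash flow over time (or all of them, if there are fewer) can be computed exactly in time polynomial in $K$ and in the input size.

**A Strongly Polynomial Bound.** The identity in Lemma 4 is Walras's law. To see this, regard $\ell_w$ as the price of a good located at $w$. Regard the arc $e=vw$ as an agent who owns $\nu_e$ units of that good, and who values the goods at $v$ and $w$ at $1$ and $\gamma_e$ per unit, respectively.

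Conditions (3) say that this agent spends her budget $\nu_e\ell_w$ optimally when she pays $x_e$ for the good at $v$ and keeps the rest in her own good. Flow conservation says that all markets clear. This reading gives the following result.

**Theorem 6.** Computing a thin flow with resetting reduces, in strongly polynomial time, to computing an equilibrium of a linear exchange market with at most $m+1$ agents. Hence, it can be done in strongly polynomial time.

## 6 Discussion and Future Works

We showed that each phase of a Nash flow over time can be computed efficiently, in any network and for any queue pattern.

Our results do not bound the number of phases, which can be exponential (Cominetti, Correa, and Olver 2022). Corollary 1 therefore does not give a polynomial-time algorithm for the whole equilibrium.

A first open question is whether the special form of our market, in which each agent cares about at most two goods, allows a much faster combinatorial algorithm. A second one concerns thin flows with spillback (Sering and Vargas Koch 2019) or with several commodities. There, the flow on an arc is no longer governed by the labels of its two endpoints alone, and the proof of Theorem 2 does not apply.

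# Appendix

## A Results Used as Black Boxes

The first result is the central-cut ellipsoid method (Grötschel, Lovász, and Schrijver 1993, Theorem 3.2.1), applied to an oracle that always returns a cut.

**Lemma 2(a).** Suppose that a polynomial-time oracle maps each $y\in\mathbb Q^n$ to a nonzero $a(y)\in\mathbb Q^n$. Given rationals $R,\beta>0$, one can compute in polynomial time queries $y^1,\dots,y^T$ such that the set

$$\{y\in\mathbb R^n:\ \|y\|_2\le R,\ \ \langle a(y^j),y-y^j\rangle\ge0\ \ \forall j\}$$

has volume at most $\beta$. In particular, the number of queries and their encoding lengths are polynomial.

The second result concerns *linear exchange markets*. There are at least two agents. Agent $i$ owns one unit of good $i$ and has rational utility $U_{ij}\ge0$ per unit of good $j$. An *equilibrium* consists of prices $p_j>0$ and payments $q_{ij}\ge0$ such that $\sum_jq_{ij}=p_i$ for all $i$, $\sum_iq_{ij}=p_j$ for all $j$, and $q_{ij}>0$ only if $j$ maximizes $U_{ij}/p_j$.

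**Lemma 2(b)** (Gale 1976; Garg and Végh 2019)**.** If the directed graph with arc set $\{(i,j):U_{ij}>0\}$ is strongly connected, then an equilibrium exists and can be computed in strongly polynomial time.

Lemma 2(b) is used only for Theorem 6.

## B Proofs of Theorems and Lemmas

### Proof of Lemma 1

Let $(\ell,x)$ be a thin flow, and let $e=vw\in E$. All labels are nonnegative by (1). If $x_e>0$, then (2) gives $x_e\le\nu_e\ell_w$ and $\ell_w\ge\gamma_e\ell_v$. If $x_e=0$, then $x_e\le\nu_e\ell_w$ holds trivially. If $x_e<\nu_e\ell_w$, then the inequality $\ell_w\le\rho_e(\ell_v,x_e)$ from (1) forces $\ell_w\le\gamma_e\ell_v$. Thus, (3) holds on $E$. Saturating the return arcs satisfies (3) on them and yields a circulation.

Conversely, let $(\ell,x)$ be a balanced response. For each $e=vw\in E$, either $x_e=\nu_e\ell_w$ or $\ell_w\le\gamma_e\ell_v$. Hence $\ell_w\le\rho_e(\ell_v,x_e)$, and (3) gives equality when $x_e>0$. Since $\rho_e$ is nondecreasing in its first argument, induction in topological order gives $\ell'\ge\ell$.

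Call a node *used* if it is $s$ or has positive inflow on $E$. Both endpoints of an arc of $E$ with positive flow are used, because demands are nonnegative. We show by induction that $\ell'_w=\ell_w$ for every used node $w$. This is clear for $s$. Otherwise, choose $e=vw$ with $x_e>0$. Then

$$\ell_w\le\ell'_w\le\rho_e(\ell'_v,x_e)=\rho_e(\ell_v,x_e)=\ell_w.$$

It follows that $\ell'$ satisfies (2), and it satisfies (1) by construction. ∎

### Proof of Theorem 1

For existence, we follow the fixed-point argument of Cominetti, Correa, and Larré (2015). The set $X$ of $d^\epsilon$-flows is nonempty and convex, and it is compact because the network is acyclic. For $x\in X$, Equation (1) and $\ell_s=1$ define labels $\ell(x)$ that are continuous in $x$. Call $e=vw$ *tight* for $x$ if $\ell_w(x)=\rho_e(\ell_v(x),x_e)$. Let $\Gamma(x)$ be the set of flows in $X$ supported on the arcs that are tight for $x$.

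Every node other than $s$ has a tight entering arc, so it is reached from $s$ by a tight path. Hence, $\Gamma(x)$ is nonempty, and it is clearly convex. The graph of $\Gamma$ is closed. Indeed, let $x^j\to x$ and $y^j\to y$ with $y^j\in\Gamma(x^j)$. If $y_e>0$, then $e$ is tight for $x^j$ for all large $j$, and so it is tight for $x$. By Kakutani's theorem, some $x$ belongs to $\Gamma(x)$. Then $(\ell(x),x)$ is a thin flow.

Next, we bound the labels. By acyclicity, each arc carries at most the total demand $u+(n-1)\epsilon\le nH$. Thus, (1) gives $\ell_w\le\max\{H\ell_v,nH^2\}$ for every $vw\in E$. By induction, a node that is $j$ arcs away from $s$ has label at most $nH^{j+1}\le\Lambda$. If $\epsilon>0$, every $w\ne s$ has an entering arc $e$ with $x_e>0$, and so $\ell_w\ge x_e/\nu_e>0$.

Finally, the flow constraints and Equation (1) pass to the limit by continuity. So does Equation (2), since an arc with positive flow in the limit has positive flow along a tail of the sequence. ∎

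### Proof of Theorem 2

By Lemma 1 and Theorem 1, we may regard $(\ell^*,x^*)$ as a positive balanced response. Let $r_v:=\ell_v/\ell^*_v>0$, so that $r_s=1$. We claim that every $e=vw\in E_\epsilon$ satisfies

$$(x_e-r_wx^*_e)\Big(\frac1{r_v}-\frac1{r_w}\Big)\ge0.\tag{7}$$

This is obvious if $r_w=r_v$.

Suppose that $r_w>r_v$. We must show that $x_e\ge r_wx^*_e$, and we may assume $x^*_e>0$. Then $\ell^*_w\ge\gamma_e\ell^*_v$ by (3), and therefore

$$\ell_w=r_w\ell^*_w>r_v\ell^*_w\ge\gamma_er_v\ell^*_v=\gamma_e\ell_v.$$

By (3) again, $x_e=\nu_e\ell_w=r_w\nu_e\ell^*_w\ge r_wx^*_e$.

Suppose that $r_w<r_v$. We must show that $x_e\le r_wx^*_e$, and we may assume $x_e>0$. Then $\ell_w\ge\gamma_e\ell_v$, and therefore

$$\ell^*_w=\ell_w/r_w>\ell_w/r_v\ge\gamma_e\ell_v/r_v=\gamma_e\ell^*_v.$$

Thus $x^*_e=\nu_e\ell^*_w$, and $x_e\le\nu_e\ell_w=r_wx^*_e$. This proves (7).

Grouping the terms of $\langle\ell^*,c(\pi)\rangle$ by arc and applying (7), we obtain

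$$\langle\ell^*,c(\pi)\rangle=\sum_{e=vw\in E_\epsilon}x_e\Big(\frac1{r_v}-\frac1{r_w}\Big)\ge\sum_{e=vw\in E_\epsilon}x^*_e\Big(\frac{r_w}{r_v}-1\Big).$$

Since $x^*$ is a circulation, we have $\sum_{e=vw\in E_\epsilon}x^*_e\ln(r_w/r_v)=0$. Moreover, for every $a>0$, the inequality $\ln a\le2(\sqrt a-1)$ gives $a-1-\ln a\ge(\sqrt a-1)^2$. Subtracting the zero sum, we get

$$\langle\ell^*,c(\pi)\rangle\ge\sum_{e=vw\in E_\epsilon}x^*_e\Big(\sqrt{r_w/r_v}-1\Big)^2.$$

All the terms are nonnegative, so we may keep only those of the return arcs. For each $v\ne s$, the return arc $vs$ carries $d^\epsilon_v\ge\epsilon$ under $x^*$, and $r_s/r_v=\ell^*_v/\ell_v$. The result follows. ∎

### Proof of Theorem 3

Let $\mu$ be a $\delta$-correlated labeling. Since $0<\ell^*_v\le\Lambda$ for all $v$, we have

$$\mathbb E_{\pi\sim\mu}\langle\ell^*,c(\pi)\rangle\le n\Lambda\delta\le\epsilon\eta^2.$$

By Theorem 2, some response $(\ell,x)$ in the support satisfies $\big|\sqrt{\ell^*_v/\ell_v}-1\big|\le\eta$ for all $v$. For $\eta\le\frac14$, this implies

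$$1-2\eta\le(1+\eta)^{-2}\le\ell_v/\ell^*_v\le(1-\eta)^{-2}\le1+4\eta.$$

Hence, $|\ell_v-\ell^*_v|\le4\eta\ell^*_v\le4\eta\Lambda$. ∎

### Proof of Lemma 3

Each case of (5), together with $0\le x_e\le\nu_e\ell_w$, implies (3). Since $x$ is a $d$-flow, setting the flow on the return arc to $u$ gives a balanced response of $\mathcal N_0$.

Now let $(\ell^*,x^*)$ be a thin flow of $\mathcal N_\tau$ with $\|\tilde\ell-\ell^*\|_\infty\le\tau/(4H)$. For $e=vw\in E$, let $g^*_e:=\ell^*_w-\gamma_e\ell^*_v$. Then $|g_e-g^*_e|\le(1+H)\tau/(4H)\le\tau/2$. By Lemma 1, the pair $(\ell^*,x^*)$ satisfies (3), and so:

- if $g_e>\tau/2$, then $g^*_e>0$ and $x^*_e=\nu_e\ell^*_w$;
- if $g_e<-\tau/2$, then $g^*_e<0$ and $x^*_e=0$;
- otherwise, $|g^*_e|\le\tau$.

The conservation equation at each $v\ne s$ is off by exactly $\tau$. Therefore, $z^*:=(\ell^*,x^*)$ violates each constraint of $S(\tilde\ell)$ by at most $\tau$.

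Split each equation into two inequalities and multiply every row by $D$. The system takes the form $Az\le b$, with $k$ variables, integral $A$ and $b$, and entries of $A$ at most $H$ in absolute value. Moreover, $Az^*\le b+H\tau\mathbf 1$.

Suppose that the system is infeasible. By Farkas' lemma, some extreme ray $\lambda$ of the cone $\{\lambda\ge0:A^\top\lambda=0\}$ satisfies $b^\top\lambda<0$. Its support is a minimal linearly dependent set of rows of $A$, so it has at most $k+1$ elements. By Cramer's rule, we can scale $\lambda$ to be integral with entries at most $k!\,H^k$. Then $b^\top\lambda\le-1$, and

$$0=\lambda^\top Az^*\le b^\top\lambda+H\tau\|\lambda\|_1\le-1+\tau\,(k+1)!\,H^{k+1}=-\tfrac12.$$

This is a contradiction. ∎

### Proof of Lemma 4

The labels are positive, $\ell_s=1$, and (3) holds by construction. The quantity $\langle y,c(\pi(y))\rangle$ equals $y_s$ times the sum, over all nodes, of outflow minus inflow. Each arc contributes $x_e-x_e=0$ to this sum. ∎

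### Proof of Theorem 4

Let $N:=\sum_{e\in E_\epsilon}\nu_e$ and $\xi:=\delta/(2N)$. Since $N\ge\epsilon\ge\delta$, we have $\xi\le\frac12$. By (3), every positive response $\pi$ satisfies $c_v(\pi)\ge-\sum_{e=wv\in E_\epsilon}\nu_e$ for all $v$. Consequently,

$$\langle h,c(\pi)\rangle\ge-2\xi N=-\delta\qquad\forall h\in[0,2\xi]^V.\tag{8}$$

We apply Lemma 2(a) with $R:=2n$ and $\beta:=\xi^n/2$, using the following oracle.

- If $y_v\le0$ for some $v$, return the $v$-th unit vector.
- Otherwise, compute and record the response $\pi(y)$ of Lemma 4. If $c(\pi(y))=0$, stop and output the point mass on $\pi(y)$, which is a $\delta$-correlated labeling. If not, return $c(\pi(y))$.

Assume that the method does not stop early. We claim that some distribution over the recorded responses is a $\delta$-correlated labeling.

Suppose not. By LP duality, there is a probability vector $\bar y\in\mathbb R^V$ with $\langle\bar y,c(\pi)\rangle>\delta$ for every recorded $\pi$. (If no response was recorded, any probability vector will do.) Consider the cube $Q:=\bar y+[\xi,2\xi]^V$. Every $y\in Q$ has all its coordinates in $(0,2]$. Thus, $\|y\|_2\le R$, and $y$ satisfies all the cuts given by unit vectors. For any other query $y^j$, Lemma 4 and (8) give

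$$\langle c(\pi(y^j)),y-y^j\rangle=\langle c(\pi(y^j)),y\rangle>\delta-\delta=0.$$

Hence, $Q$ satisfies all the cuts. Its volume is $\xi^n>\beta$, which contradicts Lemma 2(a) and proves the claim.

There are polynomially many recorded responses, each of polynomial encoding length. Therefore, Problem (4) restricted to them is an explicit LP of polynomial size, with value at most $\delta$. Solving it gives the required distribution. ∎

### Proof of Theorem 5

The numbers in Step 1 have polynomial encoding length, and they satisfy $\eta\le\frac14$ and $0<\delta\le\epsilon\le1$. By Theorem 4, Step 2 takes polynomial time. In particular, the support of $\mu$ has polynomial size.

By Theorem 1, the network $\mathcal N_\tau$ has a thin flow. Let $\ell^*$ be its label vector. By Theorem 3, the support of $\mu$ contains a response whose labels are within $4\eta\Lambda=\tau/(4H)$ of $\ell^*$. By Lemma 3, at least one of the systems in Step 3 is feasible, and any solution to any of them is a balanced response of $\mathcal N_0$. Each system is an LP of polynomial size.

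By Lemma 1, Step 4 outputs a thin flow. Each of its labels is a product of at most $n$ speed ratios with either $1$ or a number $x_e/\nu_e$. Hence, this step also takes polynomial time. ∎

### Proof of Corollary 1

The thin-flow instance of a phase only involves $u$ and a subset of the original capacities, with $\gamma_e\in\{0,1\}$. By Theorem 5, its labels can be written as $\ell=p/Q$, where the integers $p_v$ and $Q$ have length polynomial in the original input size, regardless of the phase. It remains to bound the encoding lengths of the breakpoints.

Suppose that $\theta$, the entries of $L(\theta)$, and the transit times are integer multiples of $1/D'$. A bounded phase has length

$$\alpha=\frac{Q\,|z_e|}{|p_w-p_v|}$$

for some arc $e=vw$ with $p_w\ne p_v$. Then $\alpha$ and the entries of $\alpha\ell$ are integer multiples of $1/(D'|p_w-p_v|)$. Moreover, $\alpha\le Q|z_e|$, and $|z_e|\le\Delta_e+\max_{v'}L_{v'}(\theta)$. Thus, each phase adds only polynomially many bits to the common denominator and to the magnitudes. After $K$ phases, all the numbers have length at most $K$ times a polynomial in the input size. ∎

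### Proof of Theorem 6

Let $W$ be the set of nodes from which $t$ can be reached. Let $F\subseteq E_0$ be the set of arcs with both endpoints in $W$, including the return arc $ts$. The graph $(W,F)$ is strongly connected and has no loops.

We build a market with one agent and one good for each arc of $F$. For $e=vw$ and $f\in F$, we set

$$U_{ef}:=\begin{cases}\nu_f&\text{if the head of }f\text{ is }v,\\ \gamma_e\nu_f&\text{if the head of }f\text{ is }w,\\ 0&\text{otherwise.}\end{cases}$$

For any $e,f\in F$, there is a walk in $(W,F)$ that starts with $f$ and ends with $e$. Read backwards, it is a path of positive utilities from $e$ to $f$. Thus, Lemma 2(b) applies, and it returns an equilibrium $(p,q)$.

We first show that $p_f/\nu_f$ depends only on the head of $f$. Let $f$ and $f'$ have the same head. Since $p_f>0$, some agent $e$ pays for $f$. Every agent has positive utility for some good, and so $U_{ef}>0$. As $U_{ef}/\nu_f=U_{ef'}/\nu_{f'}$, the optimality of $f$ for $e$ gives $p_f/\nu_f\le p_{f'}/\nu_{f'}$. Equality follows by symmetry.

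For $w\in W$, let $\ell_w>0$ be the common value of $p_f/\nu_f$ over the arcs $f\in F$ with head $w$. We scale $(p,q)$ so that $\ell_s=1$. For $e=vw\in F$, let $x_e$ be the total payment of agent $e$ for goods with head $v$. Her budget is $\nu_e\ell_w$, so she pays $\nu_e\ell_w-x_e\ge0$ for goods with head $w$.

Her utility per unit of money is $1/\ell_v$ for the former goods and $\gamma_e/\ell_w$ for the latter. Therefore, $x_e>0$ implies $\ell_w\ge\gamma_e\ell_v$, and $x_e<\nu_e\ell_w$ implies $\ell_w\le\gamma_e\ell_v$. These are Conditions (3).

Summing the clearing conditions of the goods with head $v\in W$, we obtain

$$\sum_{f=wv\in F}\nu_f\ell_v=\sum_{e=vw\in F}x_e+\sum_{f=wv\in F}(\nu_f\ell_v-x_f).$$

Hence, $x$ is a circulation on $F$.

Finally, set all the labels outside $W$ and all the flows outside $F$ to zero. Every arc outside $F$ has its head outside $W$, so it satisfies (3). We have obtained a balanced response of $\mathcal N_0$, which Lemma 1 turns into a thin flow. Apart from the call to Lemma 2(b), the construction uses a number of arithmetic operations polynomial in $m$, on numbers of polynomial length. ∎
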